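\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Ancient solutions to the Allen-Cahn equation on the line]{Ancient solutions to the Allen-Cahn equation on the line: classification and infinitely many layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all solutions of
$$u_t=u_{xx}+u-u^3,\qquad (x,t)\in\R\times(-\infty,0],$$
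with no assumption on their energy or on their zeros. They are parametrized by the sequences with $\sum_n\gamma_n^2\le1$. The solutions with $k$ layers, of the type found by del Pino and Gkikas, are those with $\gamma_0^2+\dots+\gamma_k^2=1$ and $\gamma_k\neq0$, and every ancient solution is a limit of multiple-layer ones. We then construct ancient solutions with infinitely many prescribed zeros, and show that the critical density for this problem is $1/\pi$. The set $\pi\Z$ is not the zero set of an ancient solution, but it becomes one when a single point is removed.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The Allen-Cahn equation \cite{ac}
$$u_t=\Delta u+f(u),\qquad f(u)=u-u^3,$$
is the gradient flow of the energy
$$E(u)=\int \tfrac12|\nabla u|^2+F(u),\qquad F(u)=\tfrac14(1-u^2)^2 .$$
It describes the motion of the interfaces between the phases $u=\pm1$. On the line the interfaces are points, and they move only because they attract each other. This slow motion was analyzed by Carr and Pego \cite{cp} and by Fusco and Hale \cite{fh}. Eckmann and Rougemont \cite{er} followed infinitely many distant interfaces forward in time.

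\medskip
This paper is concerned with the {\em ancient solutions}
\begin{equation}\label{ac}
u_t=u_{xx}+f(u)\quad\text{in }\R\times(-\infty,0].
\end{equation}
We denote by $\cA$ the set of all classical solutions of \eqref{ac}, with the topology of locally uniform convergence.

A single layer is given by the steady state $w(x)=\tanh(x/\sqrt2)$. For $k\ge0$ and $\xi\in\R^k$ put
$$z(x;\xi)=\sum_{j=1}^k(-1)^{k-j}w(x-\xi_j)+\frac{1+(-1)^k}{2},$$
which tends to $1$ as $x\to+\infty$. We call $u\in\cA$ a {\em $k$-layer solution}, and write $u\in\cM_k^\pm$, if for some $\xi(t)$
\begin{equation}\label{layer}
\|u(\cdot,t)\mp z(\cdot\,;\xi(t))\|_{L^\infty}\to0,\qquad \xi_{j+1}(t)-\xi_j(t)\to\infty\qquad\text{as }t\to-\infty .
\end{equation}
We set $\cM_k=\cM_k^+\cup\cM_k^-$. For every even $k$, del Pino and Gkikas \cite{dg} constructed a $k$-layer solution with $\xi=\xi^0+o(1)$. Here $\xi^0$ is an explicit solution of a first order Toda system, namely
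\begin{equation}\label{xi0}
\xi^0_{j+1}(t)-\xi^0_j(t)=\frac1{\sqrt2}\log\frac{48|t|}{j(k-j)},\qquad \sum_{j=1}^k\xi_j^0(t)=0 .
\end{equation}

The case $k=2$ goes back to Chen, Guo and Ninomiya \cite{cgn}. Recently K.~Wang and L.~Wang \cite[Theorem 2.7]{ww} proved that if the energy of a solution is bounded, then its limit as $t\to-\infty$ is an integer multiple of $E(w)$, and they identified the solutions for which this integer is one. For the corresponding wave equation, clusters of finitely many kinks were classified by Jendrej and Lawrie \cite{jl}. Without an energy bound, $\cA$ is the global attractor of the equation on the line. Such attractors are infinite dimensional, and they have been studied through entropy bounds and unstable manifolds; see Zelik \cite{z}. We know of no earlier description of the whole of $\cA$.

\medskip
Our first result gives such a description, and locates the multiple-layer solutions in it. Let
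$$\mathbb B=\Big\{(\gamma_0,\gamma_1,\dots):\ \gamma_n\in\R,\ \sum_{n\ge0}\gamma_n^2\le1\Big\},$$
with the topology of coordinatewise convergence.

\begin{theorem}\label{t1}
There is an odd homeomorphism $\Gamma=(\Gamma_0,\Gamma_1,\dots)$ of $\cA$ onto $\mathbb B$ with the following properties.
\begin{itemize}
\item[(i)] For every $n$, the vectors $(\Gamma_i(u))_{i\le n}$ and $(\partial_x^iu(0,0))_{i\le n}$ determine each other.
\item[(ii)] For every $k\geq 0$, $\ \Gamma(\cM_k^\pm)=\{\gamma\in\mathbb B:\ \gamma_0^2+\dots+\gamma_k^2=1,\ \pm\gamma_k>0\}$.
\end{itemize}
In particular $\bigcup_k\cM_k$ is dense in $\cA$. It is also the set of solutions of bounded energy, and every $u\in\cM_k^\pm$ satisfies \eqref{layer} with $\xi_j=\xi_j^0+x_*$ for some $x_*\in\R$.
\end{theorem}

By Keller's theorem on compact convex sets \cite{ke}, $\cA$ is therefore a Hilbert cube. The coordinate $\Gamma_n$ is defined in terms of the $n$-layer solutions. For $u\not\equiv\pm1$ the first two are
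$$\Gamma_0=u(0,0),\qquad \Gamma_1=\frac{\sqrt2\,u_x(0,0)}{\sqrt{1-u(0,0)^2}},$$
and $\Gamma_0^2+\Gamma_1^2\le1$ is the gradient bound $\frac12u_x^2\le F(u)$ of Modica and Ilmanen \cite{mo,il}. This bound is thus one of a sequence of sharp inequalities which together characterize the Taylor series of ancient solutions.

\medskip
Theorem \ref{t1} rests on an extremal property of the multiple-layer solutions. Let $X=(x_1,\dots,x_k)$ be real points, repetitions allowed, and let $\omega_X(x)=\prod_j(x-x_j)$. Two solutions {\em agree on $X$} if at time $0$ their difference vanishes on $X$, counting multiplicities.

\begin{theorem}\label{t2}
Let $u\in\cA$ and let $X$ consist of $k$ points. If $u\in\cM_j$ for some $j<k$, then no other element of $\cA$ agrees with $u$ on $X$. Otherwise exactly one $B^+\in\cM_k^+$ and exactly one $B^-\in\cM_k^-$ agree with $u$ on $X$. Moreover, unless $u=B^\pm$,
\begin{equation}\label{pick}
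\pm\,\frac{B^\pm(x,0)-u(x,0)}{\omega_X(x)}>0\quad\text{for all }x\in\R .
\end{equation}
\end{theorem}

This allows us to take $k=\infty$. Let $Z=(x_j)_{j\in I}$ be a nondecreasing sequence with finitely many terms in each bounded set, where $I$ is a finite or infinite set of consecutive integers. We call $Z$ {\em admissible} if some $u\in\cA\setminus\{0\}$ vanishes on $Z$ at time $0$, counting multiplicities. For $\ell>\pi$ let $W_\ell$ be the periodic steady state which has zero set $\ell\Z$ and is positive on $(0,\ell)$.

\begin{theorem}\label{t3}
\begin{itemize}
\item[(i)] If $Z$ is admissible, there is $B_Z\in\cA$, unique up to sign, whose zeros at time $0$ are exactly $Z$ and such that $|u(\cdot,0)|\le|B_Z(\cdot,0)|$ for every $u\in\cA$ that vanishes on $Z$.
\item[(ii)] If $Z$ is nonempty and $x_{j+1}-x_j\ge\ell>\pi$ for all $j$, then $Z$ is admissible and
$$W_\ell\big(\min\{d,\ell/2\}\big)\le|B_Z(x,0)|\le w(d),\qquad d=\dist(x,Z).$$
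\item[(iii)] $Z$ is admissible if $|x_j|\ge\pi(|j|+\delta)$ for some $\delta>\frac14$ and all large $|j|$.
\item[(iv)] $Z$ is not admissible if $I=\Z$ and $|x_j|\le\pi|j|$ for all large $|j|$.
\item[(v)] $Z$ is not admissible if $I$ has an infinite end along which $\limsup x_j/j<\pi$.
\end{itemize}
\end{theorem}

Since $W_\ell-w\to0$ uniformly on $[0,\ell/2]$ as $\ell\to\infty$, part (ii) gives ancient solutions with a transition layer at each of infinitely many given points. Parts (iii) and (v) require no separation. They show that $Z$ is a zero set if its upper density is less than $1/\pi$ on both half-lines, and is not one if its lower density exceeds $1/\pi$ on one of them.

At density $1/\pi$ both cases occur. The set $\pi\Z$ is excluded by (iv), while a translate of $\pi\Z\setminus\{0\}$ satisfies (iii) with $\delta=\frac12$. We do not decide the sequences $x_j=\pi(j+\delta\sgn j)$ with $0<\delta\le\frac14$. For a general $Z$ we have only the implicit criterion of Proposition \ref{pmax}.

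\medskip
The statements are modelled on Schur's theory of bounded analytic functions \cite{sc}, with $k$-layer solutions in the role of Blaschke products of degree $k$. We obtain these solutions as limits of solutions that start from step functions with $k$ jumps. For one jump this is the known construction of steepest fronts; see \cite{dgm,na}. The use of such step functions in linear interpolation problems, and of Borsuk's theorem to find them, comes from \cite{hr} and from the theory of perfect splines \cite{ka,mrw}.

Sections 2 and 3 contain the preliminary material. Section 3 is a standard modulation analysis, in the spirit of \cite{cp,dg,jl}. Theorems \ref{t2} and \ref{t1} are proved in Sections 4 and 5, and Theorem \ref{t3} in Sections 6 and 7.

\section{The linear problem}

In this section we study the zeros of the difference $v=u-\tilde u$ of two solutions. It satisfies
\begin{equation}\label{lin}
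v_t=v_{xx}+c(x,t)v
\end{equation}
with $c=1-u^2-u\tilde u-\tilde u^2$.

We first collect some standard facts. Comparison with the supersolutions
$$1+\frac1{\sqrt{2(t+T)}}+\frac{\sqrt2}{R-x}+\frac{\sqrt2}{R+x},\qquad R,T\to\infty,$$
shows that $|u|\le1$ for every $u\in\cA$. Hence $u$ extends to $t>0$ and all its derivatives are bounded independently of $u$. Thus $\cA$ is compact, and convergence in $\cA$ is convergence in $C^\infty_{loc}$. Bounded solutions are real analytic in $x$ after their initial time \cite{tb}. If $c$ is bounded, a nontrivial bounded solution of \eqref{lin} cannot vanish identically at a later time \cite{an}. So the zeros of $v(\cdot,t)$ have finite multiplicity, and an element of $\cA$ is determined by its Taylor series in $x$ at $(0,0)$.

\begin{notation}
Zeros are counted with multiplicity, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ refer to $L^2$. We write $g\in\cP_k$ if there are no points $y_0<\dots<y_k$ with $(-1)^{k-j}g(y_j)<0$ for all $j$. Points where $g$ jumps are disregarded.
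\end{notation}

Thus $g\in\cP_k$ means that $g$ changes sign at most $k$ times, and that its last sign is $+$ if it changes sign exactly $k$ times. This class is closed under pointwise limits of continuous functions.

\subsection{The number of zeros}
We need Sturm's theorem (see \cite{an}) in a form that keeps track of the last sign.

\begin{lemma}\label{sturm}
Let $0\le\theta\le1$, and let $v\not\equiv0$ be the difference of two bounded solutions of $u_t=u_{xx}+\theta f(u)$ for $t\ge t_1$, whose initial data are continuous except for finitely many jumps. Let $t_2>t_1$.
\begin{itemize}
\item[(a)] If $x_0$ is a zero of order $m$ of $v(\cdot,t_2)$ and $\e>0$, then $v(\cdot,t)$ changes sign at least $m$ times in $(x_0-\e,x_0+\e)$ for all $t<t_2$ close to $t_2$.
\item[(b)] If $v(\cdot,t_1)\in\cP_k$, then $v(\cdot,t_2)$ belongs to $\cP_k$ and has at most $k$ zeros.
\item[(c)] If in (b) there are exactly $k$ zeros, then $v(x,t_2)>0$ for large $x$. Moreover, for $t_1<t<t_2$ the function $v(\cdot,t)$ has exactly $k$ zeros. They are simple, and they converge to those of $v(\cdot,t_2)$ as $t\uparrow t_2$.
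\end{itemize}
\end{lemma}

\begin{proof}
(a) The function $v$ solves an equation of the form \eqref{lin}. It follows that $\partial_t^i\partial_x^lv=\partial_x^{2i+l}v$ at $(x_0,t_2)$ whenever $2i+l\le m$. By Taylor's formula, $r^{-m}v(x_0+ry,t_2-r^2)$ converges as $r\to0$ to a nonzero multiple of the Hermite polynomial $e^{-\partial_y^2}y^m$. This polynomial has $m$ simple real zeros.

(b) Suppose first that $v(\cdot,t_1)$ is continuous. By the maximum principle, every component of $\{v\ne0\}$ in $\R\times[t_1,t_2]$ meets the line $t=t_1$. Forbidden points $y_0<\dots<y_k$ at time $t_2$ can therefore be joined to that line by paths on which $v\ne0$. Consecutive paths are disjoint, so their endpoints are forbidden points at time $t_1$. This shows that $v(\cdot,t_2)\in\cP_k$. If there are jumps, multiply $v(\cdot,t_1)$ by continuous cutoffs that vanish at the jumps, solve \eqref{lin} and pass to the limit. The bound on the number of zeros now follows from (a).

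(c) Let $x$ lie to the right of all zeros of $v(\cdot,t_2)$. By (a), for $t$ slightly less than $t_2$ there are $k$ sign changes to the left of $x$. Hence $v(x,t)\ge0$, and so $v(x,t_2)>0$. If $v(\cdot,t)$ had fewer than $k$ sign changes for some $t\in(t_1,t_2)$, then it or its negative would lie in $\cP_{k-1}$, contrary to (b). So it has $k$ simple zeros, and their convergence follows from (a).
\end{proof}

\subsection{The case of $k$ distant wells}
For $d\in\R$ set
$$c_d(x)=1-w(x)^2-w(x)w(x-d)-w(x-d)^2,\qquad \phi_d(x)=\frac{w(x)-w(x-d)}{d},$$
with $\phi_0=w'$. In this subsection we assume that $k\ge1$ and that, uniformly in $x$ as $t\to-\infty$,
\begin{equation}\label{wells}
c(x,t)=-2+\sum_{j=1}^k\big(c_d(x-\xi_j(t))+2\big)+o(1),\qquad \xi_{j+1}-\xi_j\to\infty .
\end{equation}

\begin{proposition}\label{pnodal}
Let $v$ solve \eqref{lin} for $t\le t_0$, with $\sup_t\|v(\cdot,t)\|<\infty$. Suppose that $v$, $v_x$ and $v_{xx}$ decay exponentially in $x$, locally uniformly in $t$. Then $v(\cdot,t)$ cannot have exactly $k$ zeros, all simple, for every $t\le t_0$.
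\end{proposition}

The proof uses the quadratic form $Q_t(g)=\int_\R g_x^2-c(x,t)g^2$ on $H^1(\R)$.

\begin{lemma}\label{coer}
As $t\to-\infty$ we have $Q_t(g)\ge-o(1)\|g\|^2$. There is $\mu>0$ such that, for large $|t|$, $Q_t(g)\ge\mu\|g\|^2$ whenever $g$ is orthogonal to the $k$ functions $\phi_d(\cdot-\xi_j(t))$.
\end{lemma}

\begin{proof}
We have $\phi_d>0$, $\phi_d''+c_d\phi_d=0$ and $c_d(\pm\infty)=-2$. So $0$ is the lowest eigenvalue of $-\partial_x^2-c_d$, and it is simple and isolated. Hence for some $\mu>0$
\begin{equation}\label{gap}
\int_\R g_x^2-c_dg^2\ge2\mu\Big(\|g\|^2-\frac{\langle g,\phi_d\rangle^2}{\|\phi_d\|^2}\Big)\ge0 .
\end{equation}
Choose $\chi_1,\dots,\chi_k$ with $\sum\chi_j^2=1$ and $\|\chi_j'\|_{L^\infty}=o(1)$, such that $\chi_j=1$ on an interval centered at $\xi_j$ whose length tends to infinity. Then $Q_t(g)=\sum_jQ_t(\chi_jg)+o(1)\|g\|^2$. On the support of $\chi_j$ we have $c=c_d(\cdot-\xi_j)+o(1)$. Also $\langle(1-\chi_j)g,\phi_d(\cdot-\xi_j)\rangle=o(1)\|g\|$. It remains to apply \eqref{gap} to each $\chi_jg$.
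\end{proof}

\begin{proof}[Proof of Proposition \ref{pnodal}]
Assume the contrary. The zeros depend smoothly on $t$ and divide the line into $k+1$ intervals. Let $v_0,\dots,v_k\in H^1(\R)$ be the restrictions of $v$ to these intervals, extended by zero. Integration by parts gives
$$\frac{d}{dt}\log\|v_j\|=-\frac{Q_t(v_j)}{\|v_j\|^2}.$$
Some nontrivial combination of the $v_j$ satisfies the $k$ orthogonality conditions of Lemma \ref{coer}. The intervals are disjoint, so at least one of the quotients $Q_t(v_j)/\|v_j\|^2$ is at least $\mu$. The others are at least $-o(1)$. Thus $\frac{d}{dt}\sum_j\log\|v_j\|\le-\mu/2$ for large $|t|$. It follows that $\prod_j\|v_j\|\to\infty$ as $t\to-\infty$, a contradiction.
\end{proof}

\section{The motion of the layers}

The goal of this section is to show that all $k$-layer solutions obey the same law.

\begin{proposition}\label{ptoda}
A solution $u\in\cA$ has bounded energy if and only if it belongs to some $\cM_k^\pm$. In that case there is $x_*\in\R$ such that
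$$u(\cdot,t)\mp z(\cdot-x_*;\xi^0(t))\to0\quad\text{in }L^2\cap L^\infty\text{ as }t\to-\infty .$$
Moreover $\cM_0^\pm=\{\pm1\}$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $u$ have bounded energy. The local energy identity with a cutoff $\chi(x/R)^2$, $R\to\infty$, gives $\iint u_t^2<\infty$. Since $u_t$ is Lipschitz, $u_t\to0$ uniformly as $t\to-\infty$. Every limit of $u(\cdot+y_n,t_n)$ with $t_n\to-\infty$ is then a steady state of finite energy, that is, $\pm1$ or a translate of $\pm w$.

Consequently, as $t\to-\infty$, the zeros of $u(\cdot,t)$ are simple and move apart, $u$ is close to a translate of $\pm w$ on longer and longer intervals around them, and $|u|$ is close to $1$ elsewhere. The number of zeros is bounded because the energy is. It is monotone in $t$ by Lemma \ref{sturm}, so it equals some $k$ for large $|t|$. Hence $u\in\cM_k$.

\medskip
\noindent\textbf{Step 2.} From now on let $u\in\cM_k^+$ and let $|t|$ be large. By interpolation, \eqref{layer} holds in $C^2$, so $u_t\to0$ uniformly. Hence $u(\cdot,t)$ has exactly $k$ zeros $\zeta_j(t)$, they are simple, and $\zeta_j'\to0$.

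Fix a large $L$. In the region $\min_j|x-\zeta_j|>L$, the function $y=1-|u|$ satisfies $y_t\le y_{xx}-\frac32y$. Compare it for $t>s$ with the supersolution $e^L\sum_je^{-|x-\zeta_j(t)|}+e^{s-t}$, and let $s\to-\infty$. Together with interior estimates, this gives
\begin{equation}\label{tails}
1-|u|+|u_x|+|u_{xx}|\le C\sum_{j=1}^k e^{-|x-\zeta_j(t)|}.
\end{equation}
So the energy is bounded, and $u-z(\cdot\,;\zeta)\to0$ in $L^2$. If $k=0$ then $u\equiv1$.

\medskip
\noindent\textbf{Step 3.} Let $k\ge1$, and write $w_j=(-1)^{k-j}w(x-\xi_j)$ and $z=z(\cdot\,;\xi)$. The implicit function theorem gives a $C^1$ function $\xi=\zeta+o(1)$ such that $\psi=u-z$ is orthogonal to every $w_j'$. We have $\psi\to0$ in $L^2\cap L^\infty$, and
\begin{equation}\label{psi}
\psi_t=\psi_{xx}+f'(z)\psi+S+O(\psi^2)+\sum_j\xi_j'w_j',\qquad S=z_{xx}+f(z).
\end{equation}
Set
$$a_j=e^{-\sqrt2(\xi_{j+1}-\xi_j)},\quad a_0=a_k=0,\quad V=\sum_ja_j,\quad \rho=\sum_{i<j}e^{-\sqrt2(|x-\xi_i|+|x-\xi_j|)} .$$
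Let $I_j=(m_{j-1},m_j)$, where $m_j=(\xi_j+\xi_{j+1})/2$, $m_0=-\infty$ and $m_k=\infty$. On $I_j$ we have $z=w_j+\sum_{i\ne j}g_i$, where $g_i=w_i-\sgn w_i=O(e^{-\sqrt2|x-\xi_i|})$. Since $S=f(z)-\sum_if(w_i)$, on that interval
$$S=3(1-w_j^2)\sum_{i\ne j}g_i+O\Big(\sum_{i\ne j}g_i^2\Big).$$
It follows that $|S|\le C\rho$ on $\R$. In the same way $|(f'(z)-f'(w_j))w_j'|\le C\rho$, and $|w_i'w_j'|\le C\rho$ for $i\ne j$. Note that $\|\rho\|_{L^\infty}\le CV$ and $\|\rho\|_{L^1}+\|\rho\|\le CV^{3/4}$.

Differentiating $\langle\psi,w_j'\rangle=0$, and using $\|w'\|^2=2\sqrt2/3$, we find
\begin{equation}\label{mod}
\tfrac{2\sqrt2}{3}\,\xi_j'+\langle S,w_j'\rangle=O\big((V^{3/4}+\|\psi\|)(|\xi'|+\|\psi\|)\big).
\end{equation}
Thus $|\xi'|\le C(V+\|\psi\|^2)\to0$, and $|V'|\le o(1)V$. By \eqref{psi} and Lemma \ref{coer} with $d=0$,
$$\tfrac{d}{dt}\|\psi\|^2\le-\mu\|\psi\|^2+CV^{3/2}.$$
For a large constant $C_1$, the bounded function $h=\|\psi\|^2-C_1V^{3/2}$ therefore satisfies $h'\le-\mu h$ near $-\infty$. Hence $h\le0$, that is, $\|\psi\|\le CV^{3/4}$. If $k=1$ then $V=0$, so $\psi=0$ and $\xi'=0$, and the proof is complete. Let $k\ge2$.

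Since $\|w_j'-z_x\mathbf 1_{I_j}\|_{L^1}\le CV^{1/2}$, we have
$$\langle S,w_j'\rangle=\int_{I_j}Sz_x+O(V^{3/2})=\Big[\tfrac12z_x^2-F(z)\Big]_{m_{j-1}}^{m_j}+O(V^{3/2}).$$
At $x=m_j$ we have $1-|z|=4\sqrt{a_j}+O(V)$ and $z_x=O(V)$, so $F(z)=16a_j+O(V^{3/2})$. Now \eqref{mod} becomes
\begin{equation}\label{toda}
\xi_j'=12\sqrt2\,(a_j-a_{j-1})+O(V^{3/2}).
\end{equation}

\medskip
\noindent\textbf{Step 4.} By \eqref{toda},
$$V'=24\sum_{j=1}^k(a_j-a_{j-1})^2+O(V^{5/2})\ge V^2/C .$$
Hence $V\le C/|t|$, and the error in \eqref{toda} is $O(|t|^{-3/2})$. In particular the mean $\bar\xi$ of the $\xi_j$ has a limit $x_*$.

The function $\xi^0$ solves \eqref{toda} without error, with $a_j^0=j(k-j)/(48|t|)$. For $\eta_j=\xi_j-\bar\xi-\xi_j^0$, summation by parts gives
$$\tfrac12\tfrac{d}{dt}|\eta|^2=12\sqrt2\sum_{j=1}^{k-1}a_j^0\big(1-e^{-\sqrt2(\eta_{j+1}-\eta_j)}\big)(\eta_{j+1}-\eta_j)+O(|t|^{-3/2}|\eta|).$$
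The first term on the right is nonnegative, so $\eta$ stays bounded as $t\to-\infty$. Since $\sum\eta_j=0$, that term is then at least $\nu|\eta|^2/|t|$ for some $\nu\in(0,\frac12)$. Thus $\frac d{dt}(|t|^\nu|\eta|)\ge-C|t|^{\nu-3/2}$, and $|\eta|\le C|t|^{-\nu}$.
\end{proof}

\section{The interpolation problem}

This section is devoted to Theorem \ref{t2}. We identify $\Sp^k$ with the set of polynomials $p=p_0+\dots+p_kx^k$ such that $\sum p_j^2=1$. The hemispheres $\Sp^k_\pm=\{\pm p_k\ge0\}$ are closed $k$-balls with common boundary $\Sp^{k-1}$.

\begin{notation}
{\rm i)} $U_T[p]$ is the bounded solution of $u_t=u_{xx}+f(u)$ with $u(\cdot,-T)=\sgn p$.

{\rm ii)} $\cL_k^\pm$ is the set of locally uniform limits of sequences $U_{T_n}[p^n]$ with $T_n\to\infty$ and $p^n\in\Sp^k_\pm$. We put $\cL_k=\cL_k^+\cup\cL_k^-$ and $\cL_{-1}=\emptyset$.

{\rm iii)} If $X$ consists of $k$ points, $\Lambda_Xu\in\R^k$ lists the values of $u(\cdot,0)$ on $X$, with successive derivatives at repeated points.
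\end{notation}

The sets $\cL_k^\pm$ are compact subsets of $\cA$. They satisfy $\cL_k^-=-\cL_k^+$ and $\cL_{k-1}\subset\cL_k^\pm$. The main point is to identify them.

\begin{proposition}\label{pL}
For every $k\ge0$ we have $\cL_k^\pm=\cM_k^\pm\cup\cM_0\cup\dots\cup\cM_{k-1}$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{rouche}
Let $B\in\cL_k^+$.
\begin{itemize}
\item[(a)] $(B-u)(\cdot,t)\in\cP_k$ for all $u\in\cA$ and $t\le0$.
\item[(b)] $B\in\cM_k^+\cup\cM_0\cup\dots\cup\cM_{k-1}$.
\item[(c)] If $\tilde B\in\cL_k^+$ and $\tilde B\ne B$, then $(B-\tilde B)(\cdot,0)$ has fewer than $k$ zeros.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $p\in\Sp_+^k$. Then $p\in\cP_k$. Since $|u|\le1$, also $\sgn p-u(\cdot,-T)\in\cP_k$. Apply Lemma \ref{sturm}(b) and pass to the limit.

(b) Let $U=U_T[p]$. Since $f'\le1$, both $1-U$ and $1+U$ are subsolutions of $v_t=v_{xx}+v$. By the heat kernel bound and interior estimates, $1-|U|+|U_x|\le C\sum_y e^{-|x-y|}$ at time $1-T$, where $y$ runs over the real roots of $p$. The energy is then at most $Ck$ at that time and at all later times. So $B$ has bounded energy, and Proposition \ref{ptoda} shows that $B\in\cM_j^\pm$ for some $j$. By (a) with $u=0$, we have $j\le k$, and the sign is $+$ if $j=k$.

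(c) Otherwise (a) and Lemma \ref{sturm} would make both $B-\tilde B$ and $\tilde B-B$ positive for large $x$ at time $0$.
\end{proof}

\begin{lemma}\label{degree}
Let $X$ consist of $k\ge1$ points and let $u\in\cA\setminus\cL_{k-1}$. Then $\Lambda_Xu\notin\Lambda_X(\cL_{k-1})$. The component of $\R^k\setminus\Lambda_X(\cL_{k-1})$ that contains $\Lambda_Xu$ is contained in both $\Lambda_X(\cL_k^+)$ and $\Lambda_X(\cL_k^-)$.
\end{lemma}

\begin{proof}
If $B\in\cL_{k-1}$, then $(B-u)(\cdot,0)$ has at most $k-1$ zeros, by Lemmas \ref{rouche}(a) and \ref{sturm}. This proves the first assertion.

Since $\pm1\in\cL_{k-1}$, the strong maximum principle gives $|u|<1$. Fix $T>0$. For $\theta\in[0,1]$ and $p\in\Sp^k_+$, let $v_{\theta,p}$ be the difference of the solutions of $u_t=u_{xx}+\theta f(u)$ with data $\sgn p$ and $\theta u(\cdot,-T)$ at time $-T$. The map $(\theta,p)\mapsto\Lambda_Xv_{\theta,p}$ is continuous, because $p\mapsto\sgn p$ is continuous into $L^1_{loc}$.

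Away from the roots of $p$, the function $v_{\theta,p}(\cdot,-T)$ has the sign of $p$. If $p\in\Sp^{k-1}$, Lemma \ref{sturm} shows that $v_{\theta,p}(\cdot,0)$ has at most $k-1$ zeros, so that $\Lambda_Xv_{\theta,p}\ne0$. For $\theta=0$ the map is odd on $\Sp^{k-1}$, and its degree at $0$ is odd by Borsuk's theorem. Taking $\theta=1$, we see that $p\mapsto\Lambda_XU_T[p]$ has nonzero degree on $\Sp^k_+$ at the point $\Lambda_Xu$.

Now join $\Lambda_Xu$ to a point $y$ by a path that avoids $\Lambda_X(\cL_{k-1})$. By compactness and the definition of $\cL_{k-1}$, this path avoids $\Lambda_XU_T[\Sp^{k-1}]$ for all large $T$. The degree at $y$ is then nonzero, so $y=\Lambda_XU_T[p^T]$ for some $p^T\in\Sp^k_+$. Letting $T\to\infty$ gives $y\in\Lambda_X(\cL_k^+)$. The same argument applies to $\Sp^k_-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pL}]
We use induction on $k$. The case $k=0$ holds because $\cM_0^\pm=\{\pm1\}$. For $k\ge1$, by Lemma \ref{rouche}(b) and symmetry, it suffices to show that every $u\in\cM_k^+$ lies in $\cL_k^+$.

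Fix any $k$ points $X$. As $u\notin\cL_{k-1}$, Lemma \ref{degree} provides $B\in\cL_k^+\setminus\cL_{k-1}$ that agrees with $u$ on $X$. By Lemma \ref{rouche}(b) and the induction hypothesis, $B\in\cM_k^+$.

Suppose that $v=B-u\not\equiv0$. By Lemmas \ref{rouche}(a) and \ref{sturm}(c), $v(\cdot,t)$ has exactly $k$ zeros, all simple, for every $t<0$. By Proposition \ref{ptoda}, $\|v\|$ is bounded as $t\to-\infty$, and $c=1-B^2-Bu-u^2$ satisfies \eqref{wells}, with $d$ the difference of the two shifts $x_*$. In view of \eqref{tails}, this contradicts Proposition \ref{pnodal}. Hence $u=B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For $k=0$ the statement is the strong maximum principle, so let $k\ge1$. If $u\in\cM_j$ with $j<k$, then $u\in\cL_{k-1}$. Its difference with any other element of $\cA$ then has at most $k-1$ zeros at time $0$.

Otherwise Lemma \ref{degree} gives solutions $B^\pm\in\cL_k^\pm\setminus\cL_{k-1}=\cM_k^\pm$ that agree with $u$ on $X$. They are unique by Lemma \ref{rouche}(c). If $u\ne B^\pm$, then by Lemmas \ref{rouche}(a) and \ref{sturm} the zeros of $\pm(B^\pm-u)(\cdot,0)$ are exactly $X$, and this function is positive for large $x$. This is \eqref{pick}.
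\end{proof}

\section{The choice of the parameters}

We now prove Theorem \ref{t1}, by placing all the interpolation points at the origin. Write
$$\lambda_n(u)=\partial_x^nu(0,0),\quad\Lambda_n=(\lambda_0,\dots,\lambda_{n-1}),\quad K_n=\Lambda_n(\cA),\quad \Sigma_n=\Lambda_n(\cL_{n-1}).$$
By Theorem \ref{t2} and Proposition \ref{pL}, $\Lambda_n:\cL_n^\pm\to K_n$ is a continuous bijection of compact spaces, hence a homeomorphism. So the functions
$$r_n^\pm=\lambda_n\circ\big(\Lambda_n|_{\cL_n^\pm}\big)^{-1}$$
are continuous on $K_n$, and $r_n^-(-y)=-r_n^+(y)$. Evaluating \eqref{pick} at $x=0$ gives
\begin{equation}\label{bounds}
r_n^-(\Lambda_nu)\le\lambda_n(u)\le r_n^+(\Lambda_nu)\qquad\text{for all }u\in\cA,
\end{equation}
with $\lambda_n(u)=r_n^\pm(\Lambda_nu)$ if and only if $u\in\cL_n^\pm$. Since $\cL_n^+\cap\cL_n^-=\cL_{n-1}$, the functions $r_n^\pm$ coincide exactly on $\Sigma_n$. The union of their graphs is $\Sigma_{n+1}$.

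\begin{lemma}\label{ball}
There are odd homeomorphisms $G_n$ of $K_n$ onto the closed unit ball of $\R^n$ that map $\Sigma_n$ onto the unit sphere and satisfy
\begin{equation}\label{G}
G_{n+1}(y,r)=\Big(G_n(y),\ \sqrt{1-|G_n(y)|^2}\ \frac{2r-r_n^+(y)-r_n^-(y)}{r_n^+(y)-r_n^-(y)}\Big).
\end{equation}
The last entry is understood to be $0$ when $y\in\Sigma_n$.
\end{lemma}

\begin{proof}
The set $K_0$ is a point and $\Sigma_0$ is empty. Suppose that $G_n$ has been constructed. Then $K_n\setminus\Sigma_n$ is connected, and so is
$$\Omega=\{(y,r):\ y\in K_n\setminus\Sigma_n,\ r_n^-(y)<r<r_n^+(y)\}.$$
This set does not meet $\Sigma_{n+1}$. It contains $\Lambda_{n+1}(0)$, because the zero solution is not in $\cL_n$. By Lemma \ref{degree}, $\Omega\subset K_{n+1}$. Together with \eqref{bounds}, this shows that
$$K_{n+1}=\{(y,r):\ y\in K_n,\ r_n^-(y)\le r\le r_n^+(y)\}.$$
Hence \eqref{G} is an odd bijection of $K_{n+1}$ onto the unit ball, and it maps $\Sigma_{n+1}$ onto the sphere. It is continuous also at points with $y\in\Sigma_n$, since the fraction is bounded by $1$. By compactness it is a homeomorphism.
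\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Define $\Gamma$ by $(\Gamma_0,\dots,\Gamma_{n-1})=G_n\circ\Lambda_n$ for all $n$. This is an odd continuous map from $\cA$ to $\mathbb B$, and (i) holds. It is injective because a solution is determined by its Taylor series. Given $\gamma\in\mathbb B$, the sets $\{u\in\cA:\Gamma_i(u)=\gamma_i\text{ for }i<n\}$ are compact, nested and nonempty, so they have a common point. Hence $\Gamma$ is onto, and it is a homeomorphism since $\cA$ is compact.

A solution $u$ lies in $\cM_k^\pm=\cL_k^\pm\setminus\cL_{k-1}$ exactly when $\Lambda_ku\notin\Sigma_k$ and $\lambda_k(u)=r_k^\pm(\Lambda_ku)$. By \eqref{G}, this is (ii). Finitely supported unit vectors are dense in $\mathbb B$, so $\bigcup_k\cM_k$ is dense in $\cA$. The remaining assertions are contained in Proposition \ref{ptoda}.
\end{proof}

\section{The problem with infinitely many zeros}

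In this section we prove parts (i)--(iv) of Theorem \ref{t3}. All families of points are locally finite, but they need not be ordered.

If $X$ consists of $k$ points, let $B_X\in\cM_k^+$ be the solution that agrees with $0$ on $X$. Theorem \ref{t2}, with $B^\pm=\pm B_X$, gives
\begin{equation}\label{schwarz}
\frac{B_X(\cdot,0)}{\omega_X}>0,\qquad |u(\cdot,0)|\le|B_X(\cdot,0)|\quad\text{if }u\in\cA\text{ vanishes on }X.
\end{equation}

\subsection{The maximal solution}
The next statement contains Theorem \ref{t3}(i).

\begin{proposition}\label{pmax}
For every $Z$ there is $B_Z\in\cA$, unique up to sign, such that
\begin{equation}\label{inf}
|B_Z(x,0)|=\inf\{|B_X(x,0)|:\ X\subset Z\text{ finite}\}\qquad\text{for all }x\in\R.
\end{equation}
The family $Z$ is admissible if and only if $B_Z\not\equiv0$. In that case the zeros of $B_Z(\cdot,0)$ are exactly $Z$.
\end{proposition}

\begin{proof}
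Let $X_n$ be the part of $Z$ in $[-n,n]$. By \eqref{schwarz}, $|B_{X_n}(\cdot,0)|$ decreases to the infimum in \eqref{inf}. Let $B_Z$ be the limit of a subsequence of $B_{X_n}$. It satisfies \eqref{inf}, which determines it up to sign by analyticity. It vanishes on $Z$, and at time $0$ it dominates in absolute value every solution that does. This gives the criterion.

Let $B_Z\not\equiv0$, and let $y$ be a zero of order $m$ of $B_Z(\cdot,0)$. Choose $\e>0$ so that there is no other zero in $[y-\e,y+\e]$. For small $\tau>0$ we have $B_Z\ne0$ on the segments $\{y\pm\e\}\times[-\tau,0]$, and by Lemma \ref{sturm}(a) the function $B_Z(\cdot,-\tau)$ changes sign at least $m$ times between them. Both properties hold for $B_{X_n}$ far along the subsequence.

By Lemma \ref{sturm}(c), the zeros of $B_{X_n}$ form continuous curves that end at the points of $X_n$, one curve for each point counted with multiplicity. These curves cannot cross the two segments. So at least $m$ points of $Z$ lie in $(y-\e,y+\e)$, and they all equal $y$.
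\end{proof}

We next compare two families.

\begin{lemma}\label{move}
Let $Z=(x_j)_{j\in I}$ and $Z'=(x_j')_{j\in I}$.
\begin{itemize}
\item[(a)] If every $x_j'$ lies between $x$ and $x_j$, then $|B_{Z'}(x,0)|\le|B_Z(x,0)|$.
\item[(b)] If $Z'$ is admissible and $x_j'$ lies between $0$ and $x_j$ for all but finitely many $j$, then $Z$ is admissible.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{inf} it suffices to treat finite families that differ in one point. Let these be $(Y,a)$ and $(Y,b)$, where $a<b$ and $Y$ has $k-1$ points. By \eqref{schwarz}, the corresponding solutions at time $0$ are $(x-a)g_a\omega_Y$ and $(x-b)g_b\omega_Y$ with $g_a,g_b>0$. By Lemma \ref{rouche}(c), the function $(x-a)g_a-(x-b)g_b$ has no zero. It is positive at $b$, hence everywhere. Thus $|x-a|g_a<|x-b|g_b$ for $x\le a$, and the opposite inequality holds for $x\ge b$. This is the claim.

(b) If $Z$ and $Z'$ differ in one point, (a) applies to all $x$ in a half-line, and $B_{Z'}(\cdot,0)$ does not vanish identically there. So moving finitely many points preserves admissibility. We may therefore assume that $x_j=x_j'$ for the exceptional indices and for those with $|x_j'|\le1$. Then (a) applies to all $x\in[-1,1]$.
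\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(ii) and (iv)]
The upper bound in (ii) is \eqref{schwarz} for a single point. For the lower bound let $d'=\min\{d,\ell/2\}$. After a reflection we may assume that $x+d\in Z$. The points of $Z$ can then be moved towards $x$ onto distinct points of $x+d'+\ell\Z$, where $W_\ell(\cdot-x-d')$ vanishes. Lemma \ref{move}(a) gives $|B_Z(x,0)|\ge W_\ell(d')$.

For (iv), by Lemma \ref{move}(b) it suffices to show that $B=B_{\pi\Z}$ vanishes identically. Suppose it does not. By uniqueness, the reflections about $0$ and about $\pi$ send $B$ to $\pm B$. The sign is negative because the zeros of $B(\cdot,0)$ are simple. So $B(0,t)=B(\pi,t)=0$ for all $t\le0$. By Wirtinger's inequality, $y(t)=\int_0^\pi B^2dx$ satisfies
$$y'\le-2\int_0^\pi B^4dx\le-\tfrac2\pi y^2 .$$
Hence $y(0)\le\pi/(2T)$ for every $T>0$, a contradiction.
\end{proof}

\subsection{A solution of critical density}
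By Lemma \ref{move}(b), part (iii) follows from the existence of one solution with enough zeros. We find it in the unstable manifold of $0$.

\begin{lemma}
Let $\frac14<\delta<1$. There are a nonzero $u\in\cA$, odd in $x$, and zeros $x_j'\in(\pi j,\pi(j+1))$ of $u(\cdot,0)$, $j\ge1$, such that $x_j'<\pi(j+\delta)$ for all large $j$.
\end{lemma}

\begin{proof}
Put $\varrho=1+|x|+|t|$. For $t\le0$ the function
$$Y(x,t)=\frac2\pi\int_0^1e^{(1-s^2)t}\frac{s}{\sqrt{1-s^2}}\,\sin(sx)\,ds$$
solves $Y_t=Y_{xx}+Y$. Its value at $t=0$ is the Bessel function $J_1$, and
$$\sqrt{\pi x/2}\,J_1(x)=\sin(x-\pi/4)+O(1/x)\qquad\text{as }x\to+\infty .$$
A direct estimate gives $|Y|\le C(1+|t|)^{-1/2}$. The factor in front of $\sin(sx)$ increases with $s$. For $|x|>1$, split the integral at $1-1/|x|$ and apply the second mean value theorem to the first part. This gives $|Y|\le C|x|^{-1/2}$, and hence $|Y|\le C\varrho^{-1/2}$. The same monotonicity shows that $(-1)^{j+1}J_1(\pi j)>0$ for $j\ge1$.

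Next define
$$\mathcal K(x,t)=\begin{cases}\phantom{-}\frac1\pi\int_1^\infty e^{(1-s^2)t}\cos(sx)\,ds,&t>0,\\[3pt] -\frac1\pi\int_0^1e^{(1-s^2)t}\cos(sx)\,ds,&t<0.\end{cases}$$
This is a fundamental solution of $\partial_t-\partial_x^2-1$, because it differs from the usual one by a smooth solution of the homogeneous equation. We have $|\mathcal K|\le C/|t|$ directly, and $|\mathcal K|\le C/|x|$ by the second mean value theorem. So $|\mathcal K|\le C/(|x|+|t|)$, and convolution in $\R^2$ gives $|\mathcal K|*\varrho^{-3/2}\le C\varrho^{-1/2}$.

Consider the continuous functions on $\{t\le0\}$ that are odd in $x$, with the norm $\sup\varrho^{1/2}|u|$. For small $\e>0$ the map
$$u\mapsto\e Y-\mathcal K*(u^3\mathbf 1_{t\le0})$$
is a contraction of the ball with center $\e Y$ and radius $\e$. Its fixed point belongs to $\cA$ by parabolic regularity, and
$$|u(x,0)-\e J_1(x)|\le C\e^3(1+|x|)^{-1/2}.$$
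For small $\e$ it follows that $(-1)^{j+1}u(\pi j,0)>0$ for all $j\ge1$, and that $(-1)^ju(\pi(j+\delta),0)>0$ for all large $j$. This gives the zeros.
\end{proof}

To obtain Theorem \ref{t3}(iii), we may assume that $\delta<1$. Put $x_0'=0$ and $x_{-j}'=-x_j'$, and apply Lemma \ref{move}(b) to $Z'=(x_j')_{j\in I}$.

\section{The critical density}

It remains to prove Theorem \ref{t3}(v). After a reflection, its hypothesis says that $0\le x_j\le\ell j$ for some $\ell<\pi$ and all $j\ge j_0$. If $Z$ were admissible, then so would be $(\ell j)_{j\ge j_0}$, by Lemma \ref{move}(b). It is therefore enough to prove the following.

\begin{proposition}\label{pcarl}
Let $0<\ell<\pi$. If $u\in\cA$ and $u(\ell j,0)=0$ for all large positive integers $j$, then $u\equiv0$.
\end{proposition}

We measure the exponential decay of $u$ along rays. Let $\Pi=\R\times(-\infty,0]$, and let $\Pi'$ be $\Pi$ without the half-line $\{x\le0,\ t=0\}$. For $P\in\Pi$ set
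$$\Psi(P)=\sup_{\mathcal O}\ \liminf_{R\to\infty}\Big(-\frac1{2R}\log\iint_{R\mathcal O}(u^2+u_x^2)\Big)\in[0,\infty],$$
where $\mathcal O$ runs over the bounded, relatively open neighborhoods of $P$ in $\Pi$. The function $\Psi$ is lower semicontinuous and positively homogeneous of degree one. For a smooth $\varphi(x,t)$ put
$$q=1+\varphi_x^2+\varphi_t,\qquad \mathcal H[\varphi]=\varphi_{tt}+4\varphi_x\varphi_{xt}+4(\varphi_x^2+q)\varphi_{xx}.$$
The next lemma is a Carleman estimate, and $\mathcal H[\varphi]>0$ is the usual pseudoconvexity condition on the weight. The cubic term cannot be treated as an error here. It has the right sign when $q>1$.

\begin{lemma}\label{carleman}
Let $u$ be as in Proposition \ref{pcarl} and let $P\in\Pi'$. Suppose that
\begin{equation}\label{pc}
1<q<\pi^2/\ell^2\quad\text{and}\quad\mathcal H[\varphi]>0
\end{equation}
at $P$. Then $\Psi-\varphi$ does not have a finite local minimum at $P$, relative to $\Pi$.
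\end{lemma}

\begin{proof}
Assume that it does. Subtract $|\cdot-P|^4$ from $\varphi$ and add a constant. We may then suppose that $\Psi(P)=\varphi(P)$, and that $\Psi>\varphi$ elsewhere in a small closed disc or half-disc $\mathcal O\subset\Pi'$, centered at $P$, on which \eqref{pc} holds. Let $\chi$ be a smooth cutoff on $\Pi$, supported in $\mathcal O$ and equal to $1$ near $P$.

For large $R$ set
$$\Phi=R\,\varphi(\cdot/R),\qquad\chi_R=\chi(\cdot/R),\qquad v=\chi_Re^\Phi u .$$
In the rest of the proof $q$ stands for $1+\Phi_x^2+\Phi_t$. We have $\Psi>\varphi$ on the compact set $\operatorname{supp}\nabla\chi$. A finite covering then gives $c_0>0$ such that for all large $R$
$$\mathcal E:=\iint_{\operatorname{supp}\nabla\chi_R}e^{2\Phi}(u^2+u_x^2)\le e^{-c_0R}.$$
Write
$$D=\partial_t+2\Phi_x\partial_x,\qquad Av=Dv+\Phi_{xx}v,\qquad Lv=v_{xx}+(q-u^2)v .$$
Equation \eqref{ac} gives $Av-Lv=e^\Phi\big(u(\partial_t-\partial_x^2)\chi_R-2u_x\partial_x\chi_R\big)$. With norms taken in $L^2(\Pi)$, it follows that
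\begin{equation}\label{c1}
\|Lv\|^2-2\langle Av,Lv\rangle\le C\mathcal E .
\end{equation}

We compute the cross term. Integration by parts gives
$$-2\langle Av,v_{xx}+qv\rangle=\int_{t=0}(v_x^2-qv^2)+\iint4\Phi_{xx}v_x^2+(Dq-\Phi_{xxxx})v^2 .$$
From $v=\chi_Re^\Phi u$ we get
$$2u^2vDv=\tfrac12D(u^2v^2)+(D\Phi)u^2v^2+(D\chi_R)e^\Phi u^3v,$$
and therefore
$$2\langle Av,u^2v\rangle=\tfrac12\int_{t=0}u^2v^2+\iint(D\Phi+\Phi_{xx})u^2v^2+O(\mathcal E).$$
Finally,
$$\iint\Phi_{xx}v_x^2=\iint\Phi_{xx}\big((q-u^2)v^2-vLv\big)+\tfrac12\Phi_{xxxx}v^2 .$$
Combining these identities, we obtain
\begin{align*}
-2\langle Av,Lv\rangle={}&\int_{t=0}\big(v_x^2-qv^2+\tfrac12u^2v^2\big)+\iint(Dq+4q\Phi_{xx}+\Phi_{xxxx})v^2\\
&+\iint(D\Phi-3\Phi_{xx})u^2v^2-4\iint\Phi_{xx}vLv+O(\mathcal E).
\end{align*}

We examine the four integrals, using $\Phi_{xx}=O(R^{-1})$ and $\Phi_{xxxx}=O(R^{-3})$. For large $R$ the function $v(\cdot,0)$ vanishes on $\ell\Z$. Since $q<\pi^2/\ell^2$ on its support, the first integral is nonnegative by Wirtinger's inequality. In the second, $Dq+4q\Phi_{xx}=R^{-1}\mathcal H[\varphi]\ge1/(CR)$. The third is nonnegative for large $R$, because $D\Phi=q-1+\Phi_x^2$ has a positive lower bound. The last term is at most $\frac12\|Lv\|^2+CR^{-2}\|v\|^2$ in absolute value.

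Thus \eqref{c1} yields $\|Lv\|^2+R^{-1}\|v\|^2\le C\mathcal E$. Since $\|v_x\|^2\le C\|v\|^2+\|Lv\|^2$, we conclude that
$$\iint_{\{\chi_R=1\}}e^{2\Phi}(u^2+u_x^2)\le CRe^{-c_0R}.$$
Restricting to a neighborhood of $P$ on which $\varphi\ge\varphi(P)-c_0/4$, we find $\Psi(P)\ge\varphi(P)+c_0/4$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pcarl}]
Fix $\kappa$ with $0<\kappa<\pi^2/\ell^2-1$. For $\alpha\ge0$ let
$$\varphi_\alpha=\alpha x+(\kappa-\alpha^2)t,$$
for which $q=1+\kappa$.

\medskip
\noindent\textbf{Step 1.} We claim that if $\Psi\ge\varphi_\alpha$ on $\Pi$, then $\Psi>\varphi_\alpha$ on $\Pi'$.

Suppose that equality holds at a point $P=(x,0)$ with $x>0$. For small $\e>0$, the function $\varphi=\varphi_\alpha+\e t+t^2$ satisfies \eqref{pc} at $P$, and $\varphi\le\varphi_\alpha$ for $-\e\le t\le0$. This contradicts Lemma \ref{carleman}.

For $t<0$ we use Hopf's barrier. The contact set $\{\Psi=\varphi_\alpha\}$ is closed. It does not contain the whole open half-plane, since $\varphi_\alpha$ takes negative values there. If it meets the open half-plane, there is a closed disc in $\{t<0\}$, with center $P_0$ and radius $r$, that meets the contact set on its boundary and not in its interior.

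Let $g=e^{-N|\cdot-P_0|^2}-e^{-Nr^2}$ on an annulus $r/2\le|\cdot-P_0|\le r'$, with $r'$ slightly larger than $r$. Then
$$\mathcal H[\varphi_\alpha+\e g]=\e\big((\partial_t+2\alpha\partial_x)^2+4(1+\kappa)\partial_x^2\big)g+O(\e^2).$$
The operator on the right is elliptic. Choosing first $N$ large and then $\e>0$ small, we see that $\varphi=\varphi_\alpha+\e g$ satisfies \eqref{pc} on the annulus. For small $\e$, the function $\Psi-\varphi$ is positive on both boundary circles, and it vanishes at a contact point. So it has a finite interior minimum, which again contradicts Lemma \ref{carleman}.

\medskip
\noindent\textbf{Step 2.} We claim that $\Psi=\infty$ for $t<0$.

The set of $\alpha\ge0$ such that $\Psi\ge\varphi_\alpha$ on $\Pi$ is closed and contains $0$. Let $\alpha$ belong to it, and let $\alpha<\alpha'\le\alpha+1$. In the sector $x\le(\alpha+1)t$ we have $\varphi_{\alpha'}\le0\le\Psi$. The arc of the unit circle in $\Pi$ on which $x\ge(\alpha+1)t$ is a compact subset of $\Pi'$. By Step 1 and lower semicontinuity, $\Psi-\varphi_\alpha$ has a positive lower bound on that arc. By homogeneity, $\Psi\ge\varphi_{\alpha'}$ on $\Pi$ if $\alpha'$ is close to $\alpha$. Hence $\Psi\ge\varphi_\alpha$ for all $\alpha\ge0$, and the claim follows on letting $\alpha\to\infty$.

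\medskip
\noindent\textbf{Step 3.} Apply Step 2 on the compact set $[-7,7]\times[-2,-1]$. For every large $R$ we find $T\in[R,2R]$ with
$$\int_{-7R}^{7R}u(y,-T)^2\,dy\le e^{-6R}.$$
The function $|u|$ is a subsolution of $v_t=v_{xx}+v$. So for $|x|\le R$,
$$|u(x,0)|\le\frac{e^T}{\sqrt{4\pi T}}\int_\R e^{-\frac{(x-y)^2}{4T}}|u(y,-T)|\,dy\le e^T\big(e^{-3R}+e^{-9T/4}\big).$$
Letting $R\to\infty$ gives $u(\cdot,0)\equiv0$, and hence $u\equiv0$. This also completes the proof of Theorem \ref{t3}.
\end{proof}

\end{document}
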